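\documentclass[12pt,oneside]{amsart}
\usepackage{geometry}
\usepackage{amssymb,amsmath,amsthm,tikz}
\usepackage{enumerate}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\A}{\mathsf{A}}
\newcommand{\e}{\varepsilon}
\newcommand{\Mad}{\mathbf{Mad}}
\newcommand{\dimH}{\dim_{\rm H}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\im}{Im}

\title[The critical rate in the mixed Littlewood problem]{Thick Cantor sets and the critical rate in the mixed Littlewood problem}
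\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that, for every prime $p$, the real numbers $\alpha$ with $\liminf q\log q\,|q|_p\|q\alpha\|>0$ form a set of Hausdorff dimension one, and that every sufficiently thick Cantor set contains such numbers. The same holds for every pseudo-absolute value, which proves a conjecture of Badziahin and Velani.
Moreover, the factor $\log q$ is optimal: for any non-decreasing factor of smaller order, the dimension is at most $39/64$. We also find the optimal factor for several primes at once, and for the pseudo-absolute value attached to any non-decreasing sequence.
The construction combines a robust intersection principle for Cantor sets with the uniform spectral gap of the modular curves.
\end{abstract}
\maketitle

\section{Introduction}
A basic theme in Diophantine approximation is to ask how much Dirichlet's theorem improves when denominators are rewarded for being highly divisible.
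Given a sequence $\D=(d_k)_{k\geq1}$ of integers $d_k\geq 2$, put $D_0=1$ and $D_k=d_1\cdots d_k$, and define the \textit{pseudo-absolute value}
\[
|q|_\D=\min\{1/D_k: D_k\text{ divides }q\}.
\]
The constant sequence $d_k=p$, with $p$ prime, gives the $p$-adic absolute value. The \textit{mixed Littlewood conjecture} of de Mathan and Teuli\'e \cite{dMT04} asserts that $\liminf_{q\to\infty} q\,|q|_\D\|q\alpha\|=0$ for every real $\alpha$, where $\|\cdot\|$ is the distance to the nearest integer. The quantitative form of the problem concerns the sets
\begin{equation}
\label{mad}
\Mad_\D(f)=\Big\{\alpha\in\R:\ \liminf_{q\to\infty}\ q\,f(q)\,|q|_\D\,\|q\alpha\|>0\Big\}.
\end{equation}
We write $\Mad^\lambda_\D$ when $f(q)=(\log q)^\lambda$.
\\

Most is known in the $p$-adic case. There, Einsiedler and Kleinbock \cite{EK07} proved that $\Mad_\D^0$ has Hausdorff dimension zero. Bugeaud, Haynes, and Velani \cite{BHV11} showed that $\Mad_\D^\lambda$ is null for $\lambda\leq2$ and has full measure for $\lambda>2$. Using the method of Peres and Schlag \cite{PS10}, Bugeaud and Moshchevitin \cite{BM11} showed that $\Mad_\D^2$ still has full dimension. For recent work on the fine size of $\Mad^0_\D$, see \cite{BPZ26}. To our knowledge, the strongest existence result to date is the following.

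\begin{thm}[Badziahin-Velani, \cite{BV11}]
\label{BVthm}
For every sequence $\D$, the set $\Mad_\D(\log q\cdot\log\log q)$ has Hausdorff dimension $1$. If $d_k=2^{2^k}$, then so does the set $\Mad_\D(\log\log q\cdot\log\log\log q)$.
\end{thm}

For bounded $\D$, Badziahin and Velani conjectured that the transition occurs exactly at $\lambda=1$. Their statement [ML2] is that $\Mad^\lambda_\D$ has dimension $1$ for all $\lambda\geq1$. Theorem \ref{BVthm} misses the endpoint, and they list separately, as [ML4], the problem of showing that $\Mad^1_\D$ is non-empty. On the other side of the transition, they point out that even the inequality $\dimH\Mad_\D^\lambda<1$ was unknown for $0<\lambda<1$. For unbounded $\D$, they observe that the critical factor must depend on the growth of the sequence.
\\

In this article, we approach these questions through \textit{thickness}. Membership in $\Mad_\D(f)$ requires each of the numbers $D_k\alpha$ to be fairly badly approximable. Informally, when denominators have size about $q$, we must intersect $n\approx\log q$ Cantor sets, each of thickness about $f(q)$. The general intersection theorems for thick sets \cite{BFS19,Y21} ask for thickness of order $n\log n$, and this matches the factor $\log\log q$ in Theorem \ref{BVthm}. The same factor appears in the results of \cite{B13,FK22} on the classical Littlewood problem.

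Thickness also appears in the work of McDonald and Taylor \cite{MT22} on infinite trees in products of Cantor sets. They satisfy infinitely many intersection conditions by two devices. Thickness is verified only on small pieces, where it can be controlled. The Newhouse gap lemma, which produces a point, is then replaced by a theorem of Hunt, Kan, and Yorke \cite{HKY93}, which produces a Cantor set and so lets the construction continue. Our intersection theorem also produces a Cantor set. We apply it to large groups of conditions which can all be read on one modular curve. The spectral gap of that curve allows the entire group to be treated as a single thick set, and the logarithmic loss disappears.

In this way we prove [ML2] and [ML4], show that the dimension drops for every $\lambda<1$, and identify the critical factor for all bounded and all non-decreasing sequences.

\subsection{Acknowledgements}
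Several ingredients are borrowed. The inequality in Definition \ref{barrierdfn} is a drift condition of the kind used by Eskin, Margulis, and Mozes \cite{EMM98}, and adding weights in order to intersect sets is the mechanism of the potential game \cite{BFS19}. Lemma \ref{expansion} is modeled on the fact that an expander graph keeps a large well-connected core after a small fraction of its vertices is deleted \cite{U94}. The proof of Theorem \ref{upper} is modeled on the estimate of \cite{AKS87} for walks confined to a subset of an expander. The groups $\Gamma_0(L)$ were brought to bear on the $p$-adic Littlewood conjecture by Blackman \cite{Bl18}.

\section{Definitions \& Main results}

It costs little to treat several sequences at once.

\begin{defn}
A \textbf{system} $\D=(\D_1,\dots,\D_r)$ consists of $r\geq1$ sequences of integers greater than $1$, such that terms of different sequences are coprime. Write $D^{(i)}_k$, $k\geq0$, for the partial products of $\D_i$. A \textbf{multiplier} is an integer of the form
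\[
m=D^{(1)}_{k_1}\cdots D^{(r)}_{k_r}.
\]
By coprimality, $m$ determines $k_1,\dots,k_r$. We denote the set of multipliers by $\M$, and its \textbf{counting function} by
\[
N_\D(Q)=\#\{m\in\M:m\leq Q\}.
\]
We put $|q|_\D=|q|_{\D_1}\cdots|q|_{\D_r}$, so that $1/|q|_\D$ is the largest multiplier dividing $q$. For $f:[1,\infty)\to(0,\infty)$, the set $\Mad_\D(f)$ is defined by \eqref{mad}.
\end{defn}

\begin{defn}
A single sequence $\D=(d_k)$ is \textbf{regular} if there is $\kappa\geq1$ such that $\log d_j\leq\kappa\log d_k$ whenever $j\leq k$.
\end{defn}

\begin{remark}
\label{basic}
We will use the following facts.
\begin{itemize}
\item Bounded sequences are regular, and so are non-decreasing sequences.
\item Every system satisfies $N_\D(Q)\ll(1+\log Q)^r$. If its sequences are bounded, then $N_\D(Q)\asymp(1+\log Q)^r$.
\item A regular sequence satisfies $N_\D(Q^3)\leq(2\kappa+2)N_\D(Q)$. Indeed, if $k=N_\D(Q)$, then $D_k>Q$, and $\log d_j\geq(\log D_k)/(\kappa k)$ for all $j>k$. Hence $D_{k+\lceil2\kappa k\rceil}>Q^3$.
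\end{itemize}
\end{remark}

\begin{defn}
Let $K\subset\R$ be a \textbf{Cantor set}, that is, a non-empty compact set with no isolated points and no interior. Its \textbf{gaps} are the components of $\R\setminus K$. Let $u$ be an endpoint of a bounded gap $G$. The \textbf{bridge} at $u$ is the closed interval which starts at $u$, runs away from $G$, and stops at the first gap of length at least $|G|$. The \textbf{Newhouse thickness} $\tau(K)$ is the infimum, over all such $G$ and $u$, of the length of the bridge divided by $|G|$.
\end{defn}

We can now state the main theorem.

\begin{thm}
\label{main}
Suppose that either
\begin{enumerate}[\rm(a)]
\item $\D$ is any system of $r$ sequences and $F(q)=(1+\log q)^r$, or
\item $\D$ is a single regular sequence and $F(q)=N_\D(q)$.
\end{enumerate}
For every $\delta>0$ there exist $c,\tau_0>0$ with the following property. Every Cantor set $K$ with $\tau(K)\geq\tau_0$ contains a Cantor set $K'$ such that $\tau(K')>0$, $\dimH K'\geq1-\delta$, and
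\[
\liminf_{q\to\infty}\ q\,F(q)\,|q|_\D\,\|q\alpha\|\geq c\qquad\text{for all }\alpha\in K'.
\]
In particular, $\dimH\Mad_\D(F)=1$.
\end{thm}

The last sentence follows from the rest because the middle-$\eta$ Cantor set has thickness $(1-\eta)/(2\eta)$, which is unbounded as $\eta\to0$. Case (a) with $r=1$ gives [ML2] and [ML4]. Our second theorem goes in the opposite direction and needs no assumption on the system.

\begin{thm}
\label{upper}
Let $\D$ be any system, and let $f$ be a non-decreasing function with
\[
\liminf_{Q\to\infty}\frac{f(Q^\omega)}{N_\D(Q)}=0\qquad\text{for every }\omega\in\N.
\]
Then $\dimH\Mad_\D(f)\leq39/64$.
\end{thm}

Taking $f=1$, we see that the exceptions to the mixed Littlewood conjecture have dimension at most $39/64$ for every sequence, however fast it grows. For regular sequences and for systems of bounded sequences, Remark \ref{basic} gives $N_\D(Q^\omega)\ll_\omega N_\D(Q)$. In these cases the two theorems combine into an exact criterion.

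\begin{cor}
\label{dichotomy}
Let $\D$ be a regular sequence or a system of bounded sequences, and let $f$ be non-decreasing. If $\liminf_{Q\to\infty}f(Q)/N_\D(Q)>0$, then $\dimH\Mad_\D(f)=1$. Otherwise, $\dimH\Mad_\D(f)\leq39/64$.
\end{cor}

\begin{example}
For $|q|_p$, or for any bounded sequence, the critical factor is $\log q$. For $|q|_2|q|_3$ it is $(\log q)^2$, and for $D_k=(k+1)!$ it is $\log q/\log\log q$. For $d_k=2^{2^k}$ it is $\log\log q$. Thus the last logarithm can be deleted from both parts of Theorem \ref{BVthm}.
\end{example}

\begin{remark}
For bounded $\D$ and $\lambda<1$, Badziahin and Velani expect $\Mad_\D^\lambda$ to have dimension zero, and indeed to be empty; these are their statements [ML3] and [ML1]. We prove neither. The number $39/64=1/2+7/64$ comes from the known approximation to Selberg's eigenvalue conjecture, and the full conjecture would only lower it to $1/2$.
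\end{remark}

\section{Proofs}
The proof of Theorem \ref{main} has three steps. We first introduce a way of certifying thickness under which losses simply add when sets are intersected. We then show that an arbitrary sequence of small subsets of a modular curve can be avoided at a small loss. Finally, we sort the Diophantine conditions into groups, each of which lives on a modular curve of manageable size, and check that the losses are summable.

Throughout, $R\geq8$ is an integer. An \textit{interval of level $n\geq0$} is an interval $[iR^{-n},(i+1)R^{-n}]$ with $i\in\Z$. The \textit{children} of any compact interval $I$ are the $R$ closed intervals of equal length into which it divides, and we write $J\prec I$ if $J$ is a child of $I$.

\begin{defn}
\label{barrierdfn}
A \textbf{barrier} with \textbf{defects} $\e_0,\e_1,\ldots\geq0$ is a non-negative function $\phi$ on the intervals of all levels, such that $\phi\leq\e_0$ on level $0$ and
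\begin{equation}
\label{drift}
\frac1R\sum_{J\prec I}\phi(J)\leq\frac18\,\phi(I)+\e_{n+1}
\end{equation}
for every $I$ of level $n\geq0$. The barrier \textbf{blocks} $I$ if $\phi(I)\geq1$.
\end{defn}

The next lemma takes the place of the Hunt-Kan-Yorke theorem.

\begin{lem}[Robust intersection lemma]
\label{intersection}
Let $K$ be a Cantor set with $\tau(K)\geq2R^2$. There is an integer $n_0=n_0(K,R)\geq0$ for which the following holds. Take countably many barriers, let $\e_n$ be the sum of their $n$-th defects, and suppose that
\[
\sup_n\e_n\leq\frac18\qquad\text{and}\qquad\e_0+\dots+\e_{n_0}<R^{-n_0}.
\]
Then there is a Cantor set $K'\subset K$, with $\tau(K')\geq1/(4R)$ and $\dimH K'\geq1-\log2/\log R$, such that for all $n\geq n_0$ each point of $K'$ lies in an interval of level $n$ which none of the barriers blocks.
\end{lem}

\begin{proof}
Call an interval of level $n$ \textit{clear} if it meets no gap of $K$, bounded or not, of length at least $R^{-n-1}$. To find one, take a gap $G$ with $R^{-n_0-2}<|G|\leq R^{-n_0-1}$ for some $n_0\geq0$. A bridge at an endpoint of $G$ has length at least $2R^{-n_0}$, so it contains an interval $I_0$ of level $n_0$, and $I_0$ is clear. Next, let $I$ be a clear interval of level $n$. Two bounded gaps of length at least $R^{-n-2}$ are at distance at least $2R^{-n}$, so at most one such gap meets $I$. That gap is shorter than $R^{-n-1}$, and therefore all but at most two children of $I$ are clear.

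Let $\phi$ be the sum of the given barriers. By \eqref{drift} and induction, $\phi\leq R^n(\e_0+\dots+\e_n)$ on level $n$. Thus $\phi$ is finite, it is a barrier with defects $\e_n$, and $\phi(I_0)<1$. Whenever $\phi(I)<1$, the mean of $\phi$ over the children of $I$ is less than $1/4$, so fewer than $R/4$ of them have $\phi\geq1$.

Starting from $I_0$, retain recursively those children which are clear and have $\phi<1$. Each retained interval has at least $3R/4-2\geq R/2$ retained children. Let $K'$ be the set of points which lie in a retained interval of every level $n\geq n_0$. It is compact and perfect, and it meets no gap of $K$, so it is a Cantor subset of $K$. Dividing mass equally among retained children and applying the mass distribution principle gives $\dimH K'\geq\log(R/2)/\log R$.

Finally, let $u$ be an endpoint of a bounded gap $G'$ of $K'$, and choose $n>n_0$ with $R^{-n}<|G'|\leq R^{1-n}$. Let $I$ be a retained interval of level $n$ containing $u$. The set $K'\cap I$ has diameter at least $(R/2-2)R^{-n-1}\geq R^{-n}/4$. No gap of length at least $|G'|$ separates two of its points, so it lies in the bridge at $u$. Hence that bridge has length at least $|G'|/(4R)$.
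\end{proof}

To construct barriers we pass to the upper half-plane $\HH$, with its hyperbolic metric and area. The \textit{height} of $z\in\HH$ is
\[
h(z)=\max_{\gamma\in\SL_2(\Z)}\im\gamma z=\max_{(a,b)\in\Z^2\setminus\{0\}}\frac{\im z}{|az-b|^2}.
\]
The function $\log h$ is $1$-Lipschitz. For $L\in\N$, let $\Gamma_0(L)\subset\SL_2(\Z)$ consist of the matrices whose lower left entry is divisible by $L$, and let $Y_L=\Gamma_0(L)\backslash\HH$. This surface has area $\frac\pi3L\prod_{p\mid L}(1+1/p)\leq\frac\pi3L^2$. We write $\mu$ for area normalized to total mass $1$, and $\|\cdot\|_s$ for the norm of $L^s(\mu)$. Sets and functions on $Y_L$ are identified with their lifts to $\HH$. If $e$ divides $L$, then $z\mapsto ez$ induces a measure-preserving map $Y_L\to Y_1$. Consequently,
\begin{equation}
\label{cusp}
\mu\{z\in Y_L:h(ez)>T\}=\frac3{\pi T}\qquad(e\mid L,\ T\geq1).
\end{equation}

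To a compact interval $I$ we attach the box
\[
B_I=\{x+iy:x\in I,\ |I|\leq y\leq2|I|\},
\]
which has area $1/2$ and diameter less than $2$ (Figure \ref{boxes}). Note that $mB_I=B_{mI}$ for $m>0$. We write $g[I]$ for the mean of a function $g$ over $B_I$.

\begin{figure}[h]
\centering
\begin{tikzpicture}[xscale=1.2,yscale=0.4]
\draw (-1,0)--(5,0);
\draw[ultra thick] (0,0)--(4,0);
\draw[blue] (0,4) rectangle (4,8);
\foreach \x in {0,1,2,3} {\draw[red] (\x,1) rectangle (\x+1,2);}
\draw[dashed] (0,0)--(0,4);
\draw[dashed] (4,0)--(4,4);
\node[blue] at (2,6) {$B_I$};
\node[red,right] at (4.1,1.5) {$B_J,\ J\prec I$};
\node[below] at (2,0) {$I$};
\end{tikzpicture}
\caption{The boxes of an interval and of its children}
\label{boxes}
\end{figure}

Let $\A g(z)$ be the mean of $g$ over the disc of radius $\rho=\log R+2$ about $z$. This disc has area $2\pi(\cosh\rho-1)<24R$, and if $z\in B_I$ it contains $B_J$ for every $J\prec I$. So every bounded Borel function $g\geq0$ on $Y_L$ satisfies
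\begin{equation}
\label{children}
\frac1R\sum_{J\prec I}g[J]\leq48\,\A g(z)\qquad\text{for all }z\in B_I.
\end{equation}
It also satisfies
\begin{equation}
\label{start}
g[I]\leq C_RL^2\|g\|_1\qquad\text{if }1/R\leq|I|\leq1,
\end{equation}
where $C_R$ depends only on $R$. Indeed, up to an integer translation these boxes lie in a fixed compact set, so they project to $Y_1$, and hence to $Y_L$, with multiplicity bounded in terms of $R$.

We use two deep facts, both due to Kim and Sarnak \cite{KS03}.
\begin{enumerate}
\item[(S1)] For every $L$, the spectrum of the Laplacian on the mean-zero functions in $L^2(Y_L)$ lies in $[\frac14-(\frac7{64})^2,\infty)$.
\item[(S2)] Let $\mathsf H_e$ be the Hecke operator on $Y_1$ attached to the primitive integer matrices of determinant $e$, normalized so that $\mathsf H_e1=1$. Then $\|\mathsf H_eg\|_2\ll e^{-1/4}\|g\|_2$ for all $g\in L^2(Y_1)$ of mean zero.
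\end{enumerate}
In (S2), any exponent greater than $-\frac12+\frac7{64}$ is allowed; see \cite{COU01} for the formulation in terms of operator norms. We need (S2) only for Theorem \ref{upper}.

\begin{lem}[Uniform spectral gap]
\label{gap}
Let $\A^\circ g=\A g-\int g\,d\mu$. There is an absolute constant $C_0\geq1$ such that, on every $Y_L$,
\[
\|\A^\circ g\|_2\leq C_0R^{-25/64}\|g\|_2.
\]
Moreover, for each $1<s\leq2$ there is $R(s)$ such that $\|\A^\circ g\|_s\leq\|g\|_s/768$ on every $Y_L$ when $R\geq R(s)$.
\end{lem}

\begin{proof}
The operator $\A$ is a function of the Laplacian. At the spectral value $\xi(1-\xi)$, its multiplier is the mean of $y^\xi$ over the disc of radius $\rho$ about $i$ (see \cite[Chapters 1 and 7]{Iw02}). By (S1), on mean-zero functions we may take $\frac12\leq\operatorname{Re}\xi\leq\frac12+\frac7{64}$, so that $|y^\xi|\leq y^{1/2}(1+y^{7/64})$. The disc has area $\gg e^\rho$, and on it we have $e^{-\rho}\leq y\leq e^\rho$ and $x^2\leq2y\cosh\rho$. The modulus of the multiplier is therefore
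\[
\ll e^{-\rho/2}\int_{e^{-\rho}}^{e^\rho}(1+y^{7/64})\frac{dy}y\ll e^{-25\rho/64}.
\]
This is the first claim. The second follows from the first, the trivial bound $\|\A^\circ g\|_1\leq2\|g\|_1$, and the Riesz-Thorin theorem.
\end{proof}

We come to the central lemma. Nothing is assumed about the shape of the sets to be avoided, so each may be a union of a great many cusp neighborhoods. The size of the surface enters only once, at the level where the barrier is switched on. For $m\in\N$, we write $\ell(m)=\lceil\log_Rm\rceil$.

\begin{lem}[Small sets have thick complements]
\label{expansion}
Let $1<s\leq2$ and $R\geq R(s)$. Let $m_0,L\in\N$, and let $E_n\subset Y_L$, $n\geq\ell(m_0)$, be Borel sets which are empty for large $n$. Put
\[
u_n=\sum_{i\geq0}2^{-i}\mu(E_{n+i})^{1/s}.
\]
There is a barrier which blocks every interval $I$ of level $n\geq\ell(m_0)$ with $m_0B_I\subset E_n$, and whose defects are
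\[
\e_n=
\begin{cases}
0& n<\ell(m_0),\\
C_RL^2u_n& n=\ell(m_0),\\
48u_n& n>\ell(m_0).
\end{cases}
\]
\end{lem}

\begin{proof}
Define bounded non-negative functions on $Y_L$ by backward recursion, taking $g_n=0$ for large $n$ and
\[
g_n=\mathbf 1_{E_n}+384\,|\A^\circ g_{n+1}|.
\]
Lemma \ref{gap} gives $\|g_n\|_s\leq\mu(E_n)^{1/s}+\frac12\|g_{n+1}\|_s$, so $\|g_n\|_1\leq\|g_n\|_s\leq u_n$. For $I$ of level $n$, let $\phi(I)=g_n[m_0I]$ if $n\geq\ell(m_0)$, and $\phi(I)=0$ otherwise. Since $g_n\geq\mathbf 1_{E_n}$, the required intervals are blocked.

If $I$ has level $n=\ell(m_0)$, then $1/R<|m_0I|\leq1$, so \eqref{start} gives $\phi(I)\leq C_RL^2u_n$. This accounts for the defects up to that level. For $I$ of any level $n\geq\ell(m_0)$, we apply \eqref{children} to $m_0I$ and average over $z$ to get
\begin{align*}
\frac1R\sum_{J\prec I}\phi(J)&\leq48\,(\A g_{n+1})[m_0I]\\
&\leq48\,|\A^\circ g_{n+1}|[m_0I]+48\|g_{n+1}\|_1\\
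&\leq\frac18\phi(I)+48u_{n+1}.\qedhere
\end{align*}
\end{proof}

We will impose one condition for each multiplier $m$ and each level $n\geq\ell(m)$, namely that $h(mz)$ should not be large throughout $B_I$. We cannot put all of these conditions on one surface, because of the factor $L^2$ in Lemma \ref{expansion}. However, that factor is harmless if the first non-empty set $E_n$ comes a large multiple of $\log L$ levels after $\ell(m_0)$. This tells us how to form the groups: the larger $n-\ell(m)$ is, the more multipliers may be treated together.

\begin{defn}
A pair $(m,n)$, with $m\in\M$ and $n\geq\ell(m)$, has \textbf{age} $j\geq0$ if
\[
2^j\leq n-\ell(m)+1<2^{j+1}.
\]
A \textbf{$j$-cluster} is a non-empty set consisting of all multipliers $D^{(1)}_{k_1}\cdots D^{(r)}_{k_r}$ for which the integers
\[
t_i=\big\lfloor4r2^{-j}\log_2D^{(i)}_{k_i}\big\rfloor,\qquad 1\leq i\leq r,
\]
take prescribed values. Clusters with different $j$ are regarded as distinct. For a $j$-cluster $\cC$, we let $\cC_n$ be the set of $m\in\cC$ such that $n\geq\ell(m)$ and $(m,n)$ has age $j$.
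\end{defn}

Thus, for each pair $(m,n)$ with $n\geq\ell(m)$, there is exactly one cluster with $m\in\cC_n$.

\begin{lem}[Counting lemma]
\label{count}
Let $\D$ and $F$ be as in Theorem \ref{main}, and let $s=1+1/r$. Then, for all $n\geq0$,
\[
\sum_{\cC}(\#\cC_n)^{1/s}\ll F(R^n)^{1/s}.
\]
The sum is over all clusters, and the implied constant depends only on $R$ and $\D$.
\end{lem}

\begin{proof}
Consider case (a). If $\cC_n\neq\varnothing$ for a $j$-cluster $\cC$, then $2^j\leq n+1$. The age condition confines $\log_2m$ to a subinterval of $[0,n\log_2R]$ of length $O(2^j)$, and $4r2^{-j}\log_2m$ differs from $t_1+\dots+t_r$ by less than $r$. Hence $t_1+\dots+t_r$ takes $O(1)$ values, while each $t_i$ is $O((n+1)2^{-j})$. There are thus $O(((n+1)2^{-j})^{r-1})$ such $j$-clusters. Since $D^{(i)}_{k+1}\geq2D^{(i)}_k$, each of them has $O(2^{jr})$ elements. As $r/s=r-1+\frac1{r+1}$, the sum is
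\[
\ll(n+1)^{r-1}\sum_{2^j\leq n+1}2^{j/(r+1)}\ll(n+1)^{r/s}.
\]

In case (b) we have $r=1$ and $s=2$. Let $k=N_\D(R^n)$, so that the multipliers with $\ell(m)\leq n$ are $D_{k-i}$ for $1\leq i\leq k$. Put $x_i=n-\log_RD_{k-i}$. This is an increasing sequence of non-negative numbers, and $n-\ell(D_{k-i})=\lfloor x_i\rfloor$. By regularity, each increment $x_{i+1}-x_i=\log_Rd_{k-i}$ is at most $\kappa$ times any earlier increment. For $i\geq2$, every increment from $x_i$ onward is therefore at most $\kappa x_i/(i-1)$, and so
\[
x_i\leq x_{i'}\leq(1+2\kappa)x_i\qquad\text{for }i\leq i'\leq\min(2i,k).
\]
It follows that, for each integer $v\geq0$, the pairs $(D_{k-i},n)$ with $2^v\leq i<2^{v+1}$ have $O(1)$ different ages. By the count in case (a), these multipliers lie in $O(1)$ of the sets $\cC_n$. Since the square root is subadditive, the sum is $\ll\sum_{2^v\leq k}2^{v/2}\ll k^{1/2}$.
\end{proof}

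\subsection{Proof of Theorem \ref{main}}

\begin{proof}[Proof of Theorem \ref{main}]
Let $s=1+1/r$. Fix $R\geq\max(8,R(s))$ with $\log2/\log R\leq\delta$, and put $\tau_0=2R^2$. Let $\tau(K)\geq\tau_0$, and take $n_0$ from Lemma \ref{intersection}. Let $T\geq1$ and $n_1\geq n_0$ be parameters to be chosen below, and put $T_n=TF(R^n)$. All implied constants in this proof depend only on $R$ and $\D$.

We build one barrier for each cluster. Given a $j$-cluster $\cC$, let $m_0$ be the greatest common divisor of its elements, and let $m_0L$ be their least common multiple. Within $\cC$, each of the $r$ numbers $\log_2D^{(i)}_{k_i}$ varies by less than $2^j/(4r)$. Hence
\begin{equation}
\label{level}
\log_2L\leq2^j/4.
\end{equation}
Since $m/m_0$ divides $L$ for all $m\in\cC$, we may define
\[
E_n=\bigcup_{m\in\cC_n}\{w\in Y_L:h(mw/m_0)>T_n\}\qquad\text{for }n\geq n_1,
\]
and $E_n=\varnothing$ for $n<n_1$. These sets are empty for large $n$, and $\mu(E_n)\leq\#\cC_n/T_n$ by \eqref{cusp}. Apply Lemma \ref{expansion} to them. If $E_{\ell(m_0)+i}$ is non-empty, then $i+1\geq2^j$, because $\ell(m)\geq\ell(m_0)$ on $\cC$. In that case \eqref{level} gives $L^2\leq2^{(i+1)/2}$. So for every $n$, including $n=\ell(m_0)$, the $n$-th defect of the resulting barrier is
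\[
\ll\sum_{i\geq0,\ n+i\geq n_1}2^{-i/2}\Big(\frac{\#\cC_{n+i}}{T_{n+i}}\Big)^{1/s}.
\]
We sum over all clusters and apply Lemma \ref{count}. The total defects satisfy
\[
\e_n\ll T^{-1/s}\sum_{i\geq\max(0,\,n_1-n)}2^{-i/2}.
\]
First choose $T$, independently of $K$ and $n_1$, so that $\e_n\leq1/8$ for all $n$. Then choose $n_1$ so large that $\e_0+\dots+\e_{n_0}<R^{-n_0}$. Lemma \ref{intersection} now provides a Cantor set $K'\subset K$ of positive thickness and of dimension at least $1-\delta$. By construction, for each $\alpha\in K'$ and each $n\geq n_1$ there is an interval $I\ni\alpha$ of level $n$ such that
\begin{equation}
\label{good}
\min_{z\in B_I}h(mz)\leq T_n\qquad\text{for every }m\in\M\text{ with }m\leq R^n.
\end{equation}

It remains to translate \eqref{good} into a Diophantine inequality. In both cases of the theorem there is $C_1\geq1$ with $F(q^3)\leq C_1F(q)$; for case (b), see Remark \ref{basic}. Put $c=1/(16RC_1T)$. Let $\alpha\in K'$, and suppose that $qF(q)|q|_\D\|q\alpha\|<c$ for some large $q$. Write $q=ma$ with $m=1/|q|_\D$, and let $\psi=c/F(q)\leq1$. Our assumption says that $|q\alpha-b|<\psi/a$ for some $b\in\Z$. Choose $n$ with
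\[
R^{n-1}<qa/\psi\leq R^n.
\]
Since $q$ is large and $F(q)\ll(1+\log q)^r$, we have $q\leq R^n\leq q^3$. In particular, $n\geq n_1$ and $m\leq R^n$. Let $I$ be as in \eqref{good}. For every $z\in B_I$ we have $|z-\alpha|\leq3R^{-n}$, and so $|qz-b|\leq4\psi/a$. Therefore
\[
h(mz)\geq\frac{m\im z}{|a(mz)-b|^2}\geq\frac{ma^2R^{-n}}{16\psi^2}>\frac1{16R\psi}=C_1TF(q)\geq TF(q^3)\geq T_n.
\]
This contradicts \eqref{good}, and the theorem follows.
\end{proof}

\subsection{Proof of Theorem \ref{upper}}

The construction above worked because the forbidden cusp neighborhoods covered only a small part of each surface. Below the critical rate, they cover nearly all of it.

\begin{lem}
\label{cover}
Let $Q,T\geq1$, let $L$ be the least common multiple of the multipliers $m\leq Q$, and let
\[
S=\{z\in Y_L:h(mz)\leq T\text{ for all }m\in\M\text{ with }m\leq Q\}.
\]
Then $L\leq Q^r$ and $\mu(S)\ll_rT/N_\D(Q)$.
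\end{lem}

\begin{proof}
The number $L$ is the product over $i$ of the largest $D^{(i)}_k\leq Q$, so $L\leq Q^r$. Let $\beta=3/(\pi T)$ and $\chi=\mathbf 1_{\{h>T\}}-\beta$. By \eqref{cusp}, $\chi$ has mean zero on $Y_1$, and $\|\chi\|_2^2\leq\beta$. Let $m,m'\leq Q$ be multipliers, with indices $(k_i)$ and $(k_i')$. Write $m'/m=u/v$ in lowest terms. Then $\operatorname{diag}(u,v)$ is a primitive matrix, and its determinant $uv$ is at least $2^{\sum_i|k_i-k_i'|}$. By the definition of the Hecke operator and (S2),
\[
\Big|\int_{Y_L}\chi(mz)\chi(m'z)\,d\mu(z)\Big|=\big|\langle\chi,\mathsf H_{uv}\chi\rangle\big|\ll\beta\,2^{-\frac14\sum_i|k_i-k_i'|}.
\]
Summing over $m$ and $m'$, we find that $W(z)=\sum_{m\leq Q}\chi(mz)$ satisfies $\|W\|_2^2\ll_r\beta N_\D(Q)$. On $S$ we have $W=-\beta N_\D(Q)$, so Chebyshev's inequality completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{upper}]
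The set $\Mad_\D(f)$ is invariant under integer translations and contains no rationals. It is therefore covered by countably many translates of sets of the form
\[
Z=\{\alpha\in[0,1]:qf(q)|q|_\D\|q\alpha\|\geq c\text{ for all }q\in\N\},\qquad c>0,
\]
and it suffices to bound the dimension of $Z$. We first claim that
\begin{equation}
\label{height}
h(m(\alpha+iy))\leq\max(1,f(1/y)/c)\qquad(\alpha\in Z,\ m\in\M,\ 0<y\leq1/m).
\end{equation}
The left side equals $my/|q(\alpha+iy)-b|^2$, where $q=am$ and $(a,b)$ is a non-zero integer vector with $a\geq0$. Suppose that it exceeds $1$. Then $a\geq1$ and $q^2y^2<my$, so $q<1/y$. Since $|q(\alpha+iy)-b|^2\geq2qy\|q\alpha\|$ and $m\leq1/|q|_\D$, the left side of \eqref{height} is at most $f(q)/(2c)$. This proves the claim.

Fix integers $R\geq8$ and $\omega\geq2$. For $Q\geq R$, put
\[
n_0=\lceil\log_RQ\rceil,\qquad n_1=\omega n_0,\qquad T=8\max(1,f(Q^{2\omega})/c),
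\]
and let $L$ and $S$ be as in Lemma \ref{cover}. By that lemma and the hypothesis on $f$, there are arbitrarily large $Q$ for which $\mu(S)^{1/2}\leq R^{-25/64}$. Take such a $Q$. Note that $R^{n_1}\leq Q^{2\omega}$, and that $h$ varies by a factor less than $8$ on any box. Hence \eqref{height}, applied with $y=R^{-n}$, shows that $B_I\subset S$ whenever $I$ meets $Z$ and has level $n\in[n_0,n_1]$.

Define functions on $Y_L$ by $g_{n_1}=\mathbf 1_S$ and
\[
g_n=
\begin{cases}
48R\,\mathbf 1_S\,\A g_{n+1}& n_0\leq n<n_1,\\
48R\,\A g_{n+1}& 0\leq n<n_0.
\end{cases}
\]
By \eqref{children} and backward induction, an interval $I\subset[0,1]$ of level $n\leq n_1$ contains at most $g_n[I]$ intervals of level $n_1$ which meet $Z$. Now $\A$ is a contraction on $L^2(Y_L)$, and Lemma \ref{gap} gives
\[
\|\mathbf 1_S\A g\|_2\leq\|\A^\circ g\|_2+\mu(S)^{1/2}\|g\|_1\leq2C_0R^{-25/64}\|g\|_2.
\]
Applying \eqref{start} to the interval $[0,1]$, we conclude that the number of intervals of level $n_1$ needed to cover $Z$ is at most
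\[
C_RL^2\|g_0\|_2\leq C_R\,R^{2rn_0}\,(48R)^{n_0}\,\big(96C_0R^{39/64}\big)^{n_1}.
\]
Letting $Q\to\infty$ through admissible values, and using $48\leq R^2$, we obtain
\[
\dimH Z\leq\frac{39}{64}+\frac{\log(96C_0)}{\log R}+\frac{2r+3}\omega.
\]
Since $R$ and $\omega$ may be taken as large as we please, $\dimH Z\leq39/64$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AKS87}
M.~Ajtai, J.~Koml\'os, and E.~Szemer\'edi.
Deterministic simulation in LOGSPACE.
In {\em Proc. 19th ACM Symposium on Theory of Computing}, pages 132--140, 1987.

\bibitem{B13}
D.~Badziahin.
On multiplicatively badly approximable numbers.
{\em Mathematika}, 59(1):31--55, 2013.

\bibitem{BPZ26}
D.~Badziahin, V.~Pavlenkov, and E.~Zorin.
Positive logarithmic Hausdorff measures of exceptional sets for the $p$-adic and $t$-adic Littlewood conjectures.
arXiv:2608.22078, 2026.

\bibitem{BV11}
D.~Badziahin and S.~Velani.
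Multiplicatively badly approximable numbers and generalised Cantor sets.
{\em Adv. Math.}, 228(5):2766--2796, 2011.

\bibitem{Bl18}
J.~Blackman.
A geometric interpretation of the $p$-adic Littlewood conjecture.
arXiv preprint, 2018.

\bibitem{BFS19}
R.~Broderick, L.~Fishman, and D.~Simmons.
Quantitative results using variants of Schmidt's game: dimension bounds, arithmetic progressions, and more.
{\em Acta Arith.}, 188(3):289--316, 2019.

\bibitem{BHV11}
Y.~Bugeaud, A.~Haynes, and S.~Velani.
Metric considerations concerning the mixed Littlewood conjecture.
{\em Int. J. Number Theory}, 7(3):593--609, 2011.

\bibitem{BM11}
Y.~Bugeaud and N.~Moshchevitin.
Badly approximable numbers and Littlewood-type problems.
{\em Math. Proc. Cambridge Philos. Soc.}, 150:215--226, 2011.

\bibitem{COU01}
L.~Clozel, H.~Oh, and E.~Ullmo.
Hecke operators and equidistribution of Hecke points.
{\em Invent. Math.}, 144(2):327--351, 2001.

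\bibitem{dMT04}
B.~de Mathan and O.~Teuli\'e.
Probl\`emes diophantiens simultan\'es.
{\em Monatsh. Math.}, 143(3):229--245, 2004.

\bibitem{EK07}
M.~Einsiedler and D.~Kleinbock.
Measure rigidity and $p$-adic Littlewood-type problems.
{\em Compos. Math.}, 143(3):689--702, 2007.

\bibitem{EMM98}
A.~Eskin, G.~Margulis, and S.~Mozes.
Upper bounds and asymptotics in a quantitative version of the Oppenheim conjecture.
{\em Ann. of Math. (2)}, 147(1):93--141, 1998.

\bibitem{FK22}
R.~Fregoli and D.~Kleinbock.
On multiplicatively badly approximable vectors.
arXiv:2211.04523, 2022.

\bibitem{HKY93}
B.~R. Hunt, I.~Kan, and J.~A. Yorke.
When Cantor sets intersect thickly.
{\em Trans. Amer. Math. Soc.}, 339(2):869--888, 1993.

\bibitem{Iw02}
H.~Iwaniec.
{\em Spectral methods of automorphic forms}.
American Mathematical Society, second edition, 2002.

\bibitem{KS03}
H.~H. Kim and P.~Sarnak.
Refined estimates towards the Ramanujan and Selberg conjectures.
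Appendix 2 to H.~H. Kim, Functoriality for the exterior square of $GL_4$ and the symmetric fourth of $GL_2$.
{\em J. Amer. Math. Soc.}, 16(1):139--183, 2003.

\bibitem{MT22}
A.~McDonald and K.~Taylor.
Infinite constant gap length trees in products of thick Cantor sets.
arXiv preprint, November 2022.

\bibitem{PS10}
Y.~Peres and W.~Schlag.
Two Erd\H{o}s problems on lacunary sequences: chromatic number and Diophantine approximation.
{\em Bull. Lond. Math. Soc.}, 42(2):295--300, 2010.

\bibitem{U94}
E.~Upfal.
Tolerating a linear number of faults in networks of bounded degree.
{\em Inform. and Comput.}, 115(2):312--320, 1994.

\bibitem{Y21}
A.~Yavicoli.
Patterns in thick compact sets.
{\em Israel J. Math.}, 244(1):95--126, 2021.

\end{thebibliography}

\end{document}
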